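\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ff}{\mathfrak{f}}
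\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}}

\title{Global Wellposedness and Sharp Nonuniqueness for the Pauli-Darwin/Poisswell Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Sobolev spaces $H^s(\R^3)$ in which the Pauli-Darwin and Pauli-Poisswell systems are wellposed. For $s\ge1$ both systems are globally wellposed for data of any size, and weak solutions of finite energy are unique. For every $s<1$ both are illposed, although the scaling exponent is $1/2$: there are arbitrarily small data with two solutions, each a strong limit of smooth solutions. The first result rests on a Strichartz estimate with logarithmic loss. The second rests on an infinite chain of unstable wave packets, each of which triggers the next slower one.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
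\subsection{The equations}

The Pauli-Darwin and Pauli-Poisswell systems \cite{MM,MoM} describe a 2-spinor $u(t,x)\in\mathbb C^2$, $x\in\R^3$, moving in its own electric and magnetic potentials $V$ and $A$. In dimensionless form they read
\begin{align}
i\partial_tu&=-\tfrac12\Delta_Au+Vu-\tfrac12(\sigma\cdot B)u,\qquad B=\nabla\times A,\label{eq:pauli}\\
-\Delta V&=|u|^2,\qquad -\Delta A=\Pi J,\label{eq:poisson}\\
u(0,x)&=u_0(x),\label{eq:data}
\end{align}
with the current density
\[
J=J_0(u)-A|u|^2,\qquad J_0(u)=\Im\jb{u,\nabla u}+\tfrac12\nabla\times\jb{u,\sigma u}.
\]
Here
\begin{itemize}
\item $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A^2$, $\sigma$ is the vector of Pauli matrices, and $\jb{\cdot,\cdot}$ is the inner product of $\mathbb C^2$, linear in its second argument;
\item $\Pi$ is the Leray projection for Pauli-Darwin, and the identity for Pauli-Poisswell.
\end{itemize}
The continuity equation $\partial_t|u|^2+\nabla\cdot J=0$ gives $\Pi J=J-\partial_t\nabla V$ in the first case, and the Lorenz gauge $\nabla\cdot A+\partial_tV=0$ in the second. We treat the two systems together.

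By a \emph{solution} on an interval $I$ we mean a weakly continuous $u\in L^\infty_{\rm loc}(I,H^s)$, for some $s>1/2$, with $A,V\in L^\infty_{\rm loc}(I,\dot H^1)$ and $J\in L^\infty_{\rm loc}(I,L^{6/5})$, such that \eqref{eq:pauli}-\eqref{eq:poisson} and the continuity equation hold in the sense of distributions. For $s=1$ the bound on $J$ and the continuity equation are automatic, and these are the weak solutions of \cite{GMM}.

\subsection{Main results}

Germain, Mauser and M\"oller \cite{GMM} proved local wellposedness in $H^s$ for $s>3/2$, and the existence, without uniqueness, of global weak solutions in $H^1$. On the basis of scaling they expected local wellposedness for all $s>1/2$, see \cite[Remark 1]{GMM}. The next two theorems, valid for both systems, show that the exact range is $s\ge1$.

\begin{theorem}[\textbf{Global wellposedness}]\label{th:gwp}
Let $s\ge1$ and $u_0\in H^s(\R^3)$. Then \eqref{eq:pauli}-\eqref{eq:data} has a solution $u\in C(\R,H^s)$, which conserves charge and energy. On any interval $I\ni0$ it is the only solution in $L^\infty(I,H^1)$. The map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T],H^s)$ for every $T>0$.
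\end{theorem}

\begin{theorem}[\textbf{Nonuniqueness below the energy space}]\label{th:nonunique}
Let $s<1$. There exist data $u_0\in\bigcap_{r<1}H^r(\R^3)$, arbitrarily small in $H^s$, for which \eqref{eq:pauli}-\eqref{eq:data} has two solutions
\[
u^{(0)},u^{(1)}\in\bigcap_{r<1}C([0,1],H^r)
\]
with $u^{(0)}(t_k)\ne u^{(1)}(t_k)$ along a sequence $t_k\downarrow0$. Each of them is the limit, in $C([0,1],H^r)$ for all $r<1$, of solutions with Schwartz data.
\end{theorem}

\begin{remark}
Thus, for $s<1$ and any $T>0$, the flow on smooth data has no continuous extension from a neighborhood of $0$ in $H^s$ to $C([0,T],\mathcal D')$. In particular, wellposedness cannot be restored by asking for uniqueness only in a smaller class. We do not address the existence of solutions for arbitrary data below $H^1$.
\end{remark}

\subsection{Earlier work}

To our knowledge, the results of \cite{GMM} are the best available for these systems. Local solutions of WKB type at higher regularity were studied by Mauser, M\"oller and Yang \cite{MMY}. For the related Schr\"odinger-Maxwell system, Nakamura and Wada \cite{NW} proved global wellposedness above the energy space in 2007. Bejenaru and Tataru \cite{BT} reached the energy space in 2009 with a wave packet parametrix. In that system $A$ solves a wave equation.

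Our proof of Theorem \ref{th:gwp} needs no parametrix. It starts from Strichartz estimates on short intervals, as in Burq, G\'erard and Tzvetkov \cite{BGT}. We reduce their loss to a logarithm with a bilinear virial identity in the spirit of Planchon and Vega \cite{PV}, and with the argument behind the embedding $V^2\subset U^p$, cf.\ \cite{HHK}. Uniqueness then follows by the method of Yudovich \cite{Y}.

The idea that errors can travel from infinitely small scales to large scales in finite time goes back to Lorenz \cite{Lo}. For fluids, nonuniqueness was derived from linear instability by Vishik \cite{V} and by Albritton, Bru\'e and Colombo \cite{ABC}. It was derived from chains of separated frequencies by Palasek \cite{P} and by Coiculescu and Palasek \cite{CP}. We obtain our unstable wave from the transverse instability of a thin ring, as Mizumachi \cite{Mi} did for vortices of the planar NLS. The passage from linear to nonlinear growth follows Guo and Strauss \cite{GS}.

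\subsection{Organization of the article}

Section \ref{sec:physics} explains the mechanism and Section \ref{sec:notations} fixes notations. Sections \ref{sec:energy}, \ref{sec:elliptic} and \ref{sec:dispersive} contain the energy, elliptic and dispersive estimates, from which Theorem \ref{th:gwp} is deduced in Section \ref{sec:gwp}. We construct the unstable wave in Section \ref{sec:wave}, superpose fast copies of it in Section \ref{sec:packets}, and prove Theorem \ref{th:nonunique} in Section \ref{sec:nonunique}.

\section{The Physics}\label{sec:physics}

This section serves only as motivation. Parallel currents attract. A packet with velocity $\xi$, $|\xi|=\la\gg1$, carries the current $\xi|u|^2$ and feels the potential $-\xi\cdot A$. In its rest frame it therefore obeys, to leading order, a focusing Hartree equation with coupling constant $\la^2$. The time scale of this equation is $\mu^{-2}$, where
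\[
\mu=\la^2\|u\|_{L^2}^2\approx\|u\|_{H^1}^2 .
\]
Below $H^1$, small packets can thus have arbitrarily fast internal dynamics. This comes from the lack of Galilean invariance, and scaling does not detect it.

If the packet is an unstable standing wave, it amplifies a perturbation by a factor $\la$ in a time of order $\mu^{-2}\log\la$. When it then crosses a slightly slower packet, it passes the perturbation on, reduced by a factor of about $\la^{-1}$. We arrange infinitely many such steps in finite time. The velocities involved lie far outside the physical regime of the models.

\section{Notations and formulas}\label{sec:notations}

\subsection{Inequalities and function spaces}

We write $X\ls Y$ for $X\le CY$, $\|\cdot\|_p$ for the $L^p$ norm, $(\cdot,\cdot)$ for the $L^2$ inner product, and $\jb x=(1+|x|^2)^{1/2}$. The cutoff $\chi$ is smooth, radial, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. For dyadic $\la\ge1$ we set $g_{\le\la}=\chi(D/\la)g$, $g_1=g_{\le1}$, and $g_\la=P_\la g=g_{\le\la}-g_{\le\la/2}$ if $\la\ge2$.

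In $\R^3$ we use Hardy's inequality $\||\cdot-x|^{-1}g\|_2\ls\|\nabla g\|_2$ and the elementary bounds
\begin{equation}\label{eq:riesz}
\big\||x|^{-1}*g\big\|_\infty\ls\|g\|_1^{1/3}\|g\|_2^{2/3},\qquad
\big||x|^{-1}*g\big|\ls\jb x^{-1}\|\jb\cdot^2g\|_2 .
\end{equation}
The Strichartz estimates \cite{KT} state that, for $2/p+3/q=3/2$, $p\ge2$ and $t_0\in I$,
\[
\|g\|_{L^p(I,L^q)}\ls\|g(t_0)\|_2+\|(i\partial_t+\tfrac12\Delta)g\|_{L^1(I,L^2)}.
\]
We set $\|g\|_{\Sigma^N}=\|g\|_{H^N}+\|\jb x^Ng\|_2$. By interpolation,
\[
\|\jb x^{N-i}\nabla^ig\|_2\ls\|\jb x^Ng\|_2^{1-i/N}\|g\|_{H^N}^{i/N},\qquad 0\le i\le N.
\]

\subsection{Useful identities}

The equation for $A$ means $A=G*J$, where
\[
G(x)=\frac1{8\pi|x|}\Big(\mathrm{Id}+\frac{x\otimes x}{|x|^2}\Big)\quad\text{(Darwin)},\qquad
G(x)=\frac{\mathrm{Id}}{4\pi|x|}\quad\text{(Poisswell)}.
\]
The operator in \eqref{eq:pauli} is
\begin{gather*}
H(A,V)=-\tfrac12(\sigma\cdot\nabla_A)^2+V=-\tfrac12\Delta+\cD(A)+\tfrac12|A|^2+V,\\
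\cD(A)=iA\cdot\nabla+\tfrac i2\nabla\cdot A-\tfrac12\sigma\cdot(\nabla\times A).
\end{gather*}
We also write it as $-\frac12\Delta+iA\cdot\nabla+Q$, which defines the matrix potential $Q$. If $J_0(g,h)$ is the symmetric real-bilinear form of $J_0$, then
\begin{equation}\label{eq:dual}
\Re(g,\cD(A)h)=-\int A\cdot J_0(g,h)\,dx .
\end{equation}
A solution of $i\partial_tg=H(A,V)g+F$ satisfies
\[
\partial_t|g|^2+\nabla\cdot(\Im\jb{g,\nabla g}-A|g|^2)=2\Im\jb{g,F},
\]
and therefore
\begin{equation}\label{eq:moment}
\frac d{dt}\|\jb x^Ng\|_2\ls(1+\|A\|_\infty)\|\jb x^Ng\|_2^{1-1/N}\|g\|_{H^N}^{1/N}+\|\jb x^NF\|_2 .
\end{equation}

\section{The energy structure}\label{sec:energy}

For $u\in H^1$, the quantity
\[
\|(\sigma\cdot\nabla_A)u\|_2^2+\|\nabla A\|_2^2=\|\nabla u\|_2^2-2\int A\cdot J_0(u)\,dx+\|Au\|_2^2+\|\nabla A\|_2^2
\]
is a coercive quadratic function of $A\in\Pi\dot H^1$. Its minimizer is the unique solution in $\dot H^1$ of $A=G*J$. It depends smoothly on $u$, and
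\begin{equation}\label{eq:coercive}
\|\nabla A\|_2^2+\|Au\|_2^2=\int A\cdot J_0(u)\,dx .
\end{equation}
Hence the energy $E(u)=\|(\sigma\cdot\nabla_A)u\|_2^2+\|\nabla A\|_2^2+\|\nabla V\|_2^2$ is smooth on $H^1$, with $dE(u)w=4\Re(H(A,V)u,w)$. As observed in \cite{GMM},
\[
\|\nabla u\|_2\ls E(u)^{1/2}\big(1+\|u\|_2^{1/2}\|\nabla u\|_2^{1/2}\big),
\]
so charge and energy control the $H^1$ norm. We need the existence result of \cite{GMM} together with an energy inequality, and include a short proof.

\begin{lemma}\label{lem:weak}
For $u_0\in H^1$ there is a solution $u\in L^\infty(\R,H^1)$ with $\|u(t)\|_2\le\|u_0\|_2$ and $E(u(t))\le E(u_0)$ for all $t$.
\end{lemma}

\begin{proof}
Consider $i\partial_tu^n=1_{|D|\le n}H(A^n,V^n)u^n$ with $u^n(0)=1_{|D|\le n}u_0$, where $A^n,V^n$ are the potentials of $u^n$. This is a Hamiltonian ODE, and it conserves $\|u^n\|_2$ and $E(u^n)$. So $u^n$ is global and bounded in $H^1$, and $\partial_tu^n$ is bounded in $H^{-1}$. Along a subsequence, $u^n(t)\to u(t)$ weakly in $H^1$ and strongly in $L^4_{\rm loc}$ for every $t$. For fixed $t$, any weak limit of $(A^n,V^n)(t)$ in $\dot H^1$ solves \eqref{eq:poisson}, so it is the pair of potentials of $u(t)$. Thus $H(A^n,V^n)u^n\rightharpoonup H(A,V)u$ in $H^{-1}$ for each $t$. Dominated convergence gives the equation, and lower semicontinuity gives the inequalities.
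\end{proof}

\section{Elliptic estimates}\label{sec:elliptic}

In Sections \ref{sec:elliptic}-\ref{sec:gwp}, $u$ and $u'$ are bounded by $M$ in $H^1$, and constants may depend on $M$. We set
\[
\beta=\beta(u)=1+\sum_\la\la^{3/4}\|u_\la\|_4\gtrsim1+\|u\|_\infty .
\]

\begin{lemma}\label{lem:elliptic}
With $w=u-u'$, we have
\begin{gather}
\|A\|_\infty+\|\nabla A\|_3+\|V\|_\infty\ls1,\qquad\|\nabla A\|_2\ls\|u\|_{H^1},\qquad\|\nabla A\|_\infty\ls\beta^2,\label{eq:Abounds}\\
\|\nabla(A-A')\|_2\ls\|J_0(w,u+u')\|_{\dot H^{-1}}+\|w\|_2,\qquad\|V-V'\|_\infty\ls\|w\|_2.\label{eq:Adiff}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:coercive}, $\|\nabla A\|_2+\|Au\|_2\ls\|\nabla u\|_2$. Since $|J|\ls|u|(|\nabla u|+|Au|)$, Hardy's inequality bounds $A$ in $L^\infty$, and likewise $V$ and $V-V'$. Moreover $\|\nabla A\|_3\ls\|J\|_{3/2}\ls1$.

By Bernstein's inequality, $\|\nabla G*J_0(u_\kappa,u_{\kappa'})\|_\infty\ls(\kappa\kappa')^{3/4}\|u_\kappa\|_4\|u_{\kappa'}\|_4$. Indeed, if $\kappa'\le\kappa/8$ the product has frequency $\sim\kappa$. If $\kappa'\sim\kappa$, we use $\|\nabla G*g\|_\infty\ls\kappa^{1/2}\|g\|_2$ for $g$ of frequency $\ls\kappa$. Hardy's inequality bounds $\nabla G*(A|u|^2)$, and \eqref{eq:Abounds} follows. Finally, test
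\[
(-\Delta+\Pi|u|^2)(A-A')=\Pi\big(J_0(w,u+u')-A'(|u|^2-|u'|^2)\big)
\]
against $A-A'$, and use $\||u|^2-|u'|^2\|_{6/5}\ls\|w\|_2$.
\end{proof}

Fix a smooth symbol $\varphi$ supported in $\{1/2\le|\xi|\le2\}$, and let $P=\varphi(D/\la)$ with $\la$ large. If $u$ is a solution, then $v=Pu$ solves
\begin{equation}\label{eq:v}
i\partial_tv+\tfrac12\Delta v=iA\cdot\nabla v+f,\qquad f=[P,iA\cdot\nabla]u+P(Qu).
\end{equation}
We set $\ff_\la=\|f\|_2+\||\nabla A||v|\|_2$. Then
\begin{equation}\label{eq:vcont}
\big\|\partial_t|v|^2+\nabla\cdot(\Im\jb{v,\nabla v}-A|v|^2)\big\|_1\ls\ff_\la\|v\|_2,\qquad\Big|\frac d{dt}\|v\|_2\Big|\ls\ff_\la .
\end{equation}
A \emph{weight} is a sequence with $m_1=1$ and $2\le m_{2\la}/m_\la\le C_0$. We write $\|u\|_m^2=\sum m_\la^2\|u_\la\|_2^2$.

\begin{lemma}\label{lem:commutator}
At each time,
\begin{equation}\label{eq:fcrude}
\ff_\la\ls\sum_{\mu\gtrsim\la}\Big(\mu^{-1}+\sum_\nu\min(1,\nu/\mu)\|u_\nu\|_6\Big).
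\end{equation}
If $m$ is a weight and $m_\la/\la$ is bounded, then, with a constant depending only on $M$, $C_0$ and $\varphi$,
\begin{equation}\label{eq:ftame}
\Big(\sum_{\la\gg1}m_\la^2\ff_\la^2\Big)^{1/2}\ls\beta^2\|u\|_m .
\end{equation}
\end{lemma}

\begin{proof}
Split $A$ and $Q$ at frequency $\la/64$, and apply the usual commutator estimate to the low part of $A$. With $\tilde u_\la=\sum_{\nu\sim\la}u_\nu$ and $1/p+1/q=1/p_1+1/q_1=1/2$, this gives
\[
\ff_\la\ls\|\tilde u_\la\|_2+\|\nabla A\|_{p_1}\|\tilde u_\la\|_{q_1}+\|u\|_q\sum_{\mu\gtrsim\la}\big(\|\nabla A_\mu\|_p+\|Q_\mu\|_p\big).
\]
For \eqref{eq:fcrude} take $p=p_1=3$. In each product in $J_0(u)$, split the undifferentiated factor at frequency $\mu$. By Bernstein's inequality,
\[
\|\nabla A_\mu\|_3\ls\mu^{-1}\|J_\mu\|_3\ls\mu^{-1}\|\nabla u_{\le8\mu}\|_6+\|u_{>\mu}\|_6+\mu^{-1}.
\]
The other terms of $Q_\mu$ are $O(\mu^{-1})$ in $L^3$.

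For \eqref{eq:ftame} assume $\beta<\infty$ and take $p=2$, $p_1=\infty$. A product of two blocks of frequency $\nu\gg\mu$ is estimated in $L^{4/3}$, followed by Bernstein's inequality. In $P_\mu(A|u|^2)$ one factor has frequency $\gtrsim\mu$; if this factor is $A$, we put all three in $L^6$. For large $\mu$ we get
\[
\|\nabla A_\mu\|_2\ls\beta\sum_{\nu\gtrsim\mu}(\nu/\mu)^{1/4}\|u_\nu\|_2+\mu^{-1}\sum_{\nu\gtrsim\mu}\|\nabla A_\nu\|_2 .
\]
We apply Schur's test, using $m_\mu/m_\nu\ls\mu/\nu$. The norm $\|\nabla A\|_m$ is finite since $J\in L^2$. So the last term is absorbed for large $\mu$, while bounded $\mu$ are covered by \eqref{eq:Abounds}. Hence $\|\nabla A\|_m\ls\beta\|u\|_m$. The other terms of $Q_\mu$ are bounded in $L^2$ by $\sum_{\nu\gtrsim\mu}(\|A_\nu\|_2+\beta\|u_\nu\|_2)$. Another application of Schur's test concludes.
\end{proof}

\section{Dispersive estimates}\label{sec:dispersive}

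In this section $u$ is any solution with $\|u\|_{L^\infty(I,H^1)}\le M$, where $|I|\le1$. Space-time norms are taken over $I\times\R^3$.

\begin{proposition}\label{prop:strichartz}
We have $\int_I\beta(u(t))^2dt\ls1$, and $\|\nabla u_{\le\La}\|_{L^4L^3}^2\ls\log\La$ for $\La\ge2$.
\end{proposition}

By \eqref{eq:Abounds}, $F=(i\partial_t+\frac12\Delta)u$ is bounded in $L^\infty L^2$. Summing the Strichartz estimates over intervals of length $\la^{-1}$ gives
\begin{equation}\label{eq:crude}
\|u_\la\|_{L^2L^6}\ls\la^{-1/2},\qquad X_\la:=\la\|u_\la\|_{L^{8/3}L^4}\ls\la^{3/8}.
\end{equation}
To improve this, let $\delta$ be a small absolute dyadic constant and let $\la$ be large. Write $u_\la$ as a sum of $O(1)$ pieces $v=\varphi(D/\la)u$, each with spectrum in a ball $B(\xi_0,\delta\la)$, $|\xi_0|\sim\la$. Fix one piece, and choose coordinates $x=(x_1,x')$ with $\xi_0$ on the positive $x_1$ axis. Set
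\[
L=\log(2\la),\qquad h_\la=L+\sum_{\kappa\gtrsim\la}\frac\la\kappa X_\kappa^{4/3},\qquad\rho_\kappa(t,x_1)=\int|u_\kappa(t,x)|^2dx'.
\]

\begin{lemma}\label{lem:split}
There are kernels $k_\kappa\ge0$ with $\|k_\kappa\|_{L^1(\R)}\ls L$, and a function $\mathfrak h(t)\ge1$ with $\int_I\mathfrak h\ls h_\la$, such that
\[
|A(t,x)|\ls W(t,x_1)+\la^{-1}\mathfrak h(t),\qquad W=\sum_{\kappa\le\delta\la}\kappa\,k_\kappa*\rho_\kappa .
\]
\end{lemma}

\begin{proof}
We expand $J_0(u)$ into terms $J_0(u_\kappa,u_{\kappa'})$ with $\kappa'\le\kappa$.

\step{Fast sources.} Let $\kappa>\delta\la$. If $\kappa'\le\kappa/8$, the contribution to $\|A\|_{L^1L^\infty}$ is $\ls\kappa^{-1}\|u_\kappa\|_{L^2L^\infty}\|u_{\kappa'}\|_{L^2L^\infty}\ls\kappa^{-1}$, by \eqref{eq:crude}. If $\kappa'\sim\kappa$ it is $\ls\kappa^{-1}(X_\kappa X_{\kappa'})^{2/3}$, by \eqref{eq:riesz}. These sum to $O(h_\la/\la)$. The source $A(|u|^2-|u_{\le\delta\la}|^2)$ contributes $O(\la^{-1})$ by Hardy's inequality.

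\step{Slow sources.} Let $\kappa\le\delta\la$ and $\eta_\kappa(x_1)=\kappa\jb{\kappa x_1}^{-2}$. Since $u_\kappa$ is reproduced by a Schwartz kernel at scale $1/\kappa$, the function $g=|u_\kappa|^2+\kappa^{-2}|\nabla u_\kappa|^2$ satisfies
\[
\int g\,dx'+\kappa^{-2}\sup_{x'}g\ls\eta_\kappa*\rho_\kappa .
\]
For $\kappa'\le\kappa/8$ the product has frequency $\sim\kappa$, so
\begin{align*}
|G*J_0(u_\kappa,u_{\kappa'})|&\ls\kappa'\,\eta_\kappa*\big[(\eta_\kappa*\rho_\kappa)^{1/2}(\eta_{\kappa'}*\rho_{\kappa'})^{1/2}\big]\\
&\le(\kappa'/\kappa)^{1/2}\,\eta_\kappa*\big[\kappa\,\eta_\kappa*\rho_\kappa+\kappa'\eta_{\kappa'}*\rho_{\kappa'}\big].
\end{align*}
The sum of these terms has the required form. Let $J'$ be the sum of the terms with $\kappa'\sim\kappa$ and of $-A|u_{\le\delta\la}|^2$. Then $\int|J'|dx'\ls\sum\kappa\,\eta_\kappa*\rho_\kappa$, $\|J'\|_1\ls1$ and $\|J'\|_2\ls\la^{1/2}$. The parts of $G$ in $|x|<\la^{-3}$ and in $|x|>\la$ contribute $O(\la^{-1})$ to $G*J'$. The rest of $G$ is $\ls1_{|x_1|\le\la}(|x_1|+\la^{-3})^{-1}$, whose integral in $x_1$ is $O(L)$.
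\end{proof}

\begin{lemma}\label{lem:improved}
If $a\ge\|v\|_{L^\infty L^2}$, $a>0$ and $b\ge a+\int_I\ff_\la$, then
\[
\|v\|_{L^{8/3}L^4}\ls a\,(L^2b/a+h_\la)^{3/8}.
\]
\end{lemma}

\begin{proof}
\underline{A bilinear estimate.} For $\kappa\le\delta\la$ let
\[
N_\kappa(z)^2=\int_I\!\int|v(t,x)|^2\rho_\kappa(t,x_1-z)\,dx\,dt,\qquad N_\kappa=\sup_zN_\kappa(z)<\infty.
\]
Differentiate $\iint_{x_1-y_1>z}|v(x)|^2|u_\kappa(y)|^2dx\,dy$ in time. Up to the source terms in the two continuity equations, the result is the flux
\[
\int_{x_1-y_1=z}\big(\Im\jb{v,\partial_1v}-A_1|v|^2\big)(x)\,|u_\kappa(y)|^2-|v(x)|^2\,\Im\jb{u_\kappa,\partial_1u_\kappa}(y).
\]
Now $(\partial_1-i|\xi_0|)v$ and $\partial_1u_\kappa$ are convolutions of $v$ and $u_\kappa$ with kernels of $L^1$ norm $O(\delta\la)$, and translating either function only shifts $z$. So the time integral of the flux is at least $|\xi_0|N_\kappa(z)^2-(C\delta\la+\|A\|_{L^\infty_{t,x}})N_\kappa^2$, with $C$ absolute. For small $\delta$ and large $\la$, the supremum in $z$ and \eqref{eq:vcont} give
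\[
\la N_\kappa^2\ls ab\,\kappa^{-2}+a^2\int_I\|u_\kappa\|_2\|F_\kappa\|_2\,dt .
\]
Since $\sum\kappa\|u_\kappa\|_2\|F_\kappa\|_2\ls1$, we obtain $\sum\kappa N_\kappa^2\ls ab/\la$. As $\la^{-1}\nabla v$ is the convolution of $v$ with a kernel bounded in $L^1$,
\begin{equation}\label{eq:smoothing}
\int_I\!\int W\big(|v|^2+\la^{-2}|\nabla v|^2\big)dx\,dt\ls Lab/\la .
\end{equation}
The same proof applies, with $a=b=1$, to a free wave of unit norm with spectrum in $B(\xi_0,\delta\la)$.

\step{Subdivision of time.} Let $\tilde v(t)=e^{-it\Delta/2}v(t)$, and let $N$ be an integer comparable to $L^2b/a+h_\la$. The measure
\[
d\mathfrak m=\Big(\frac1{\la Lab}\int W|\nabla v|^2dx+\frac{\ff_\la+a\mathfrak h}{aN}\Big)dt
\]
has total mass $O(1)$. Test \eqref{eq:v} against a free wave on $I'=[t_1,t_2]$. Lemma \ref{lem:split} and \eqref{eq:smoothing} give
\[
\|\tilde v(t_2)-\tilde v(t_1)\|_2\ls a\big((N\mathfrak m(I'))^{1/2}+N\mathfrak m(I')\big).
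\]
Cut $I$ into $2^jN$ intervals of equal $\mathfrak m$-measure. On each of them, let $v^j$ be the free wave which equals $v$ at the left endpoint. Then $v^j\to v$ in $L^\infty L^2$, and the Strichartz estimates give
\[
\|v^0\|_{L^{8/3}L^4}\ls aN^{3/8},\qquad\|v^{j+1}-v^j\|_{L^{8/3}L^4}\ls a2^{-j/2}(2^jN)^{3/8}.
\]
We conclude by summing over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strichartz}]
Bounded frequencies are handled by Bernstein's inequality. By \eqref{eq:fcrude} and \eqref{eq:crude}, Lemma \ref{lem:improved} applies with $a\sim\la^{-1}$, $b\sim\la^{-1/2}$ and $h_\la\ls\la^{1/2}$. Hence $X_\la\ls\la^{1/5}$, and $\|\beta\|_{L^{8/3}(I)}\le1+\sum\la^{-1/4}X_\la\ls1$.

Next we use \eqref{eq:ftame} with $m_\la=\la$, Minkowski's inequality and \eqref{eq:vcont}. They give $c_\la>0$ with $\sum c_\la^2\ls1$ and $\|v\|_{L^\infty L^2}+\int_I\ff_\la\le c_\la/\la$. Lemma \ref{lem:improved} now yields
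\[
X_\la\ls c_\la(L^2+h_\la)^{3/8}.
\]
For $\epsilon>0$, the quantity $S=\sup_\la X_\la^{4/3}/(L+\epsilon\la^{1/2})$ is finite by \eqref{eq:crude}, and $h_\la\ls(1+S)(L+\epsilon\la^{1/2})$. Hence $S\ls1+S^{1/2}$, uniformly in $\epsilon$. Letting $\epsilon\to0$ we find $h_\la\ls L$ and $X_\la\ls c_\la L^{3/4}$. By interpolation,
\[
\|\nabla u_\la\|_{L^4L^3}\ls c_\la^{1/3}X_\la^{2/3}\ls c_\la L^{1/2}.
\]
The Littlewood-Paley inequality concludes.
\end{proof}

\section{Global wellposedness}\label{sec:gwp}

\begin{proof}[Proof of Theorem \ref{th:gwp}]
\underline{Uniqueness.} Let $u,u'$ be solutions bounded by $M$ in $H^1$, and let $w=u-u'$. By \eqref{eq:dual} and Lemma \ref{lem:elliptic},
\[
\frac d{dt}\|w\|_2^2=2\Im\big(w,(H(A,V)-H(A',V'))u'\big)
\]
is bounded in absolute value by a multiple of
\[
\|J_0(w,u+u')\|_{\dot H^{-1}}^2+\|J_0(iw,u')\|_{\dot H^{-1}}^2+\|w\|_2^2 .
\]
Let $g$ be $u$ or $u'$. By the Leibniz rule, we can move the derivative in $J_0(w,g)$ onto $g_{\le\La}$ and away from $g_{>\La}$. Since $L^{6/5}\subset\dot H^{-1}$,
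\[
\|J_0(w,g)\|_{\dot H^{-1}}\ls(\|g\|_\infty+\|\nabla g_{\le\La}\|_3)\|w\|_2+\|\nabla w\|_2\|g_{>\La}\|_3,
\]
and the last term is $O(\La^{-1/2})$. The same holds for $iw$. Gr\"onwall's lemma and Proposition \ref{prop:strichartz} give, for $|t|\le1$ and $\La\ge2$,
\[
\|w(t)\|_2^2\ls\La^{C|t|^{1/2}}\big(\|w(0)\|_2^2+\La^{-1}\big).
\]
Choose $T_0=T_0(M)$ with $CT_0^{1/2}\le1/2$, and optimize in $\La$. We obtain
\begin{equation}\label{eq:holder}
\|u(t)-u'(t)\|_2\ls\|u(0)-u'(0)\|_2^{1/2},\qquad|t|\le T_0 .
\end{equation}
Iteration proves uniqueness. Consequently the inequalities of Lemma \ref{lem:weak} hold from any initial time, so they are equalities.

\step{Regularity and continuity.} Let $\mathcal C$ be a compact set of data in $H^s$. There is a weight $m$ with $m_\la/\la^s\to\infty$ such that $\|\cdot\|_m$ is bounded on $\mathcal C$. Apply \eqref{eq:vcont} and \eqref{eq:ftame} to the weights $\min(m_\la,N\la)$, and use the charge for bounded frequencies. Gr\"onwall's lemma and Proposition \ref{prop:strichartz} give a bound independent of $N$, hence
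\[
\|u(t)\|_m\ls e^{C|t|}\|u_0\|_m,\qquad u_0\in\mathcal C .
\]
Thus $\|u_{>\La}(t)\|_{H^s}\to0$ as $\La\to\infty$, uniformly for $|t|\le T$ and $u_0\in\mathcal C$. Since $u\in C(\R,L^2)$, we get $u\in C(\R,H^s)$. Taking for $\mathcal C$ a convergent sequence with its limit, and using \eqref{eq:holder}, we get continuous dependence.
\end{proof}

By \eqref{eq:moment}, applied first with truncated weights, Schwartz data give solutions in $C(\R,\mathcal S)$.

\section{An unstable standing wave}\label{sec:wave}

Let $\be=(0,0,1)$ and $K=\be\cdot G\be$. Then $K\sim|x|^{-1}$, and $\widehat K(\zeta)$ equals $(\zeta_1^2+\zeta_2^2)/|\zeta|^4$ or $|\zeta|^{-2}$. We consider the Hartree equation
\begin{equation}\label{eq:hartree}
i\partial_\tau v=\big(-\tfrac12\Delta+\omega-K*|v|^2\big)v .
\end{equation}
Its linearization at a stationary solution $\phi$ is $\partial_\tau w=\cL w$, where
\begin{gather*}
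\cL w=-iH_0w+i(K*\varrho(w))\phi,\\
H_0=-\tfrac12\Delta+\omega-K*|\phi|^2,\qquad\varrho(w)=2\Re\jb{\phi,w}.
\end{gather*}
We regard $L^2(\R^3,\mathbb C^2)$ as a real Hilbert space; spectral notions refer to its complexification.

\subsection{Construction}

\begin{proposition}\label{prop:ring}
There are $\omega>0$ and an exponentially decaying stationary solution $\phi\in\mathcal S$ of \eqref{eq:hartree} such that $\cL$ has an eigenvalue with positive real part.
\end{proposition}

\begin{proof}
We use only the first spinor component. In cylindrical coordinates $(r,\vartheta,x_3)$, set $X=(r,x_3)$, $d=|X-X'|$ and $\bar r=\sqrt{rr'}$. If $\vartheta$ is the difference of the angles of $x$ and $x'$, then $|x-x'|^2=d^2+4\bar r^2\sin^2(\vartheta/2)$. Define
\[
K_j(X,X')=\frac1{2\pi}\int_{-\pi}^\pi K(x-x')e^{ij\vartheta}d\vartheta .
\]
For some $c_0>0$ and all $j\ge1$,
\begin{equation}\label{eq:Kj}
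\begin{gathered}
K_0=\frac{c_0}{\bar r}\log\Big(1+\frac{\bar r}d\Big)+O\Big(\frac1{\bar r}\Big),\qquad|\nabla_XK_0|\ls\frac1{rd},\\
|K_j|\ls\frac1{\bar r}\Big(1+\log\Big(1+\frac{\bar r}{jd}\Big)\Big).
\end{gathered}
\end{equation}
The first two bounds follow by direct integration. For the third, note that $K(x-x')$ decreases in $|\vartheta|$, so the region $|\vartheta|>N/j$ contributes $O(1/(N\bar r))$.

\step{Rings.} For a large integer $m$, minimize
\[
\mathcal E(v)=\|\nabla v\|_2^2-\int(K*|v|^2)|v|^2dx
\]
over $v=e^{im\vartheta}\psi(X)/\sqrt{2\pi r}$ with $\int|\psi|^2dX=1$. The infimum is finite by Hardy's inequality and negative by dilation. It is attained by concentration-compactness \cite{Li}. Indeed, a minimizing sequence keeps a fixed mass in some unit ball, and by symmetry this ball stays at a bounded distance from the axis. After a translation in $x_3$ the weak limit is nonzero. The infimum scales like the cube of the mass, which excludes splitting.

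We take a minimizer $\phi$ with $\psi\ge0$. It solves $H_0\phi=0$, and $\omega>0$ because $\mathcal E<0$. As the potential vanishes at infinity, standard elliptic estimates show that $\phi$ is Schwartz and decays exponentially. If $\mathbb E$ denotes the average with respect to $\psi(X)^2\psi(X')^2dX\,dX'$, then
\[
\mathcal E(\phi)=\|\nabla\psi\|_2^2+(m^2-\tfrac14)a^{-4}-\mathbb EK_0,\qquad\text{where }a^{-4}:=\int r^{-2}\psi^2dX .
\]
Since $\mathcal E<0$ implies $\|\nabla\phi\|_2\ls1$, we have $a^2\gtrsim m$.

\step{Concentration as $m\to\infty$.} Compare $\psi$ with a bump of width $a$ centered at $r=a^2+O(a)$, placed so as to have the same value of $\int r^{-2}\psi^2$. By \eqref{eq:Kj},
\[
a^2\|\nabla\psi\|_2^2-a^2\mathbb EK_0\le-c_0\log a+C .
\]
Let $q=a^2/\bar r$, so that $\mathbb Eq^4=1$. From $1+\bar r/d\le a\max(1,1/q)(1/a+a/d)$ we get
\[
a^2K_0\le c_0q\log a+c_0q\log(1/a+a/d)+C(1+q).
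\]
In two dimensions $\sup_X\int\psi(X')^2d^{-1}dX'\ls\|\nabla\psi\|_2$. By H\"older's inequality, the positive part of the middle term therefore has average $\ls(a\|\nabla\psi\|_2)^{1/4}$, which can be absorbed. Writing $\log_-=\max(-\log,0)$, we obtain
\[
a^2\|\nabla\psi\|_2^2+(1-\mathbb Eq)\log a+\mathbb E\big[q\log_-(1/a+a/d)\big]\ls1 .
\]
All three terms are nonnegative. The second shows that $\mathbb E(q-1)^2\to0$. The third then shows that the event $d>Na$ has probability $\ls1/\log N+o(1)$.

Hence there are centers $X_m$, with radial coordinate $r_m=a^2(1+o(1))$, such that $\psi_m(Y)=a\psi(X_m+aY)$, extended by zero, is bounded in $H^1(\R^2)$ and tight in $L^2$. Along a subsequence, $\psi_m\to\psi_\infty\ge0$ in $L^2$. The bounds above and $\mathcal E<0$ also give $m^2\ls a^2\log a$.

The restriction of $H_0$ to angular momentum $n$ is
\[
h_n=-\tfrac12\Delta_X+\frac{n^2-1/4}{2r^2}+\omega-\int K_0(X,X')\psi(X')^2dX' .
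\]
Write $a^2h_m=-\frac12\Delta_Y+U_m(Y)$. On $|Y|\le a/2$, \eqref{eq:Kj} gives $|\nabla U_m|\ls m^2a^{-3}+a\|\nabla\psi\|_2\ls1$. Testing $h_m\psi=0$ against a fixed bump in $Y$ shows that $U_m(0)$ is bounded. So, along a subsequence, $U_m$ converges locally uniformly to a globally Lipschitz function $U$. The operator $h=-\frac12\Delta+U$ is essentially self-adjoint on $C_c^\infty(\R^2)$, since $U\ge-C\jb Y$ (see \cite[Section X.5]{RS}). We have $h\psi_\infty=0$. Hence $\psi_\infty>0$, and therefore $h\ge0$.

\step{The eigenvalue.} Fix a small $\nu>0$ and let $j=\lfloor\nu a\rfloor$. We look for a solution of $\partial_\tau w=\cL w$ of the form
\[
w=\frac{e^{im\vartheta}}{\sqrt{2\pi r}}\Big(f_+e^{i(j\vartheta-\Omega\tau)}+\overline{f_-e^{i(j\vartheta-\Omega\tau)}}\Big),\qquad\Omega=\frac{mj}{r_m^2}+\frac z{a^2},\quad\Im z>0 .
\]
Let $h^\pm=a^2(h_{m\pm j}\mp mj/r_m^2)$, and let $\mathcal M_m$ be the operator with kernel $\psi_m(Y)\,a^2K_j\,\psi_m(Y')$. The equations are $(h^\pm\mp z)f_\pm=\mathcal M_m(f_++f_-)$. They have a nonzero solution if $1$ is an eigenvalue of
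\[
\mathcal B_m(z)=\mathcal M_m\big[(h^+-z)^{-1}+(h^-+z)^{-1}\big].
\]
Locally in $Y$ we have $a^2mj(r^{-2}-r_m^{-2})=O(m/a^2)\to0$. Hence $h^\pm\to h^\infty:=h+\nu^2/2$ on $C_c^\infty$. The resolvents, extended by zero to $\R^2$, then converge strongly, and so do their adjoints. Moreover, for $Y\ne Y'$,
\[
a^2K_j\to\frac1{2\pi}\int_\R K(Y_1-Y_1',t,Y_2-Y_2')e^{i\nu t}dt .
\]
By \eqref{eq:Kj}, $|a^2K_j|\ls_\nu(1+q)(1+(a/d)^{1/12})$, so $\mathbb E|a^2K_j|^3\ls_\nu1$. By uniform integrability, $\mathcal M_m\to\mathcal M$ in the Hilbert-Schmidt norm. Thus $\mathcal B_m(z)\to\mathcal B(z)$ in that norm, locally boundedly in $\Im z>0$.

Since $\widehat K\ge0$, we have $\mathcal M\ge0$. By Fatou's lemma,
\[
(\psi_\infty,\mathcal M\psi_\infty)=c\int\widehat K(\eta_1,\nu,\eta_2)\big|\widehat{\psi_\infty^2}(\eta)\big|^2d\eta>\nu^2
\]
if $\nu$ is small. For $y>0$ we have $\mathcal B(iy)=\mathcal MS_y^2$, where $S_y=\big(2h^\infty/((h^\infty)^2+y^2)\big)^{1/2}$. The largest eigenvalue of $S_y\mathcal MS_y$ is continuous in $y$ and tends to $0$ as $y\to\infty$. Testing with $\psi_\infty$ shows that it exceeds $1$ at $y=\nu^2/2$.

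So the regularized Fredholm determinant $\det_2(1-\mathcal B(z))$, which is analytic in $\Im z>0$, has a zero but does not vanish identically. By Hurwitz's theorem, $\det_2(1-\mathcal B_m(z))$ has a zero with $\Im z>0$ for some large $m$.
\end{proof}

\subsection{The linearized flow}

We fix this $\phi$, and constants may now depend on it. The operator $\cL+iH_0$ is Hilbert-Schmidt. For a compact perturbation of a skew-adjoint operator and any $c>0$, the spectrum in $\Re z\ge c$ consists of finitely many eigenvalues of finite multiplicity, and the flow on the complementary spectral subspace is $O(e^{c\tau})$. See \cite[IV.2.11, IV.2.12, V.3.1]{EN}.

Let $\gamma>0$ be the largest real part of an eigenvalue. Let $\sP$ be the spectral projection for $\Re z\ge\gamma/100$. Let $\sP_0$ be the one for $\Re z=\gamma$, and let $\cV$ be its range. There is $g\in(0,1/10]$ such that, for $\tau\ge0$,
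\begin{equation}\label{eq:flow}
\begin{gathered}
\|e^{\pm\tau\cL}\sP_0\|\ls\jb\tau^Ce^{\pm\gamma\tau},\qquad\|e^{\tau\cL}(1-\sP_0)\|\ls e^{(1-g)\gamma\tau},\\
\|e^{-\tau\cL}\sP\|\ls1,\qquad\|e^{\tau\cL}(1-\sP)\|\ls e^{\gamma\tau/100}.
\end{gathered}
\end{equation}
The range of $\sP$ lies in $\mathcal S$. This follows by bootstrapping, since off the real axis the resolvent of $H_0$ gains two derivatives and preserves polynomial weights.

We have $\cL(i\phi)=\cL\partial_j\phi=0$ and $\cL(iY_j\phi)=-\partial_j\phi$, where $Y$ now denotes the variable in $\R^3$. Hence
\begin{equation}\label{eq:null}
\sP(i\phi)=\sP(iY_j\phi)=\sP\partial_j\phi=0 .
\end{equation}
For a unit vector $e$, set $\Psi_e(Z)=\sP\big(i\,(\be\cdot G(\cdot-Z)e)\,\phi\big)$. By \eqref{eq:null} and Taylor's formula,
\begin{equation}\label{eq:Psi}
\|\Psi_e(Z)\|_2\ls\jb Z^{-3}.
\end{equation}

\subsection{The effect of a collision}

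Let $\mathcal O$ be the set of rotations $O$ such that the angle between $\be$ and $O\be$ is $\pi/4$. For $O\in\mathcal O$, $b\in\R^3$ and $0\le\delta\le1/2$, define
\begin{equation}\label{eq:T}
\cT_{O,b,\delta}[\rho]=\int_\R\int_{\R^3}\Psi_{O\be}\Big(b+r(O\be-\delta\be)+\frac{OY'}{10}\Big)\rho(Y')\,dY'\,dr .
\end{equation}
This will be the effect on $\phi$ of a passing packet with density $\rho$. By \eqref{eq:Psi}, $\|\cT_{O,b,\delta}[\rho]\|_2\ls\|\rho\|_1$.

\begin{lemma}\label{lem:transfer}
There are an integer $p\ge0$, a number $b_0>0$, a nonzero seminorm $[\,\cdot\,]$ on $\cV$ with $[w]\ls\|\varrho(w)\|_1$, and linear maps $T_{O,b}:\cV\to\cV$, continuous in $(O,b)$, with the following properties. For $w\in\cV$, $|b|\le b_0$ and $L\ge0$,
\begin{gather}
\|\sP_0\cT_{O,b,\delta}[\varrho(w)]-\delta^pT_{O,b}w\|_2\ls\delta^{p+1}\|w\|_2,\qquad\|T_{O,b}w\|_2\ls[w],\label{eq:Texp}\\
\max\big\{[e^{L'\cL}T_{O,b}w]:O\in\mathcal O,\ |b|\le b_0,\ L\le L'\le L+1\big\}\gtrsim\jb L^{-C}e^{\gamma L}[w].\label{eq:Tlow}
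\end{gather}
\end{lemma}

\begin{proof}
\underline{Expansion in $\delta$.} The map $\varrho$ does not vanish identically on $\cV$, since otherwise $\cL=-iH_0$ would be skew-adjoint there. As $\phi$ decays exponentially, $\widehat{\varrho(w)}$ is real analytic. So there is a least $p$ such that
\[
\mathsf Xw:=\partial_3^p\widehat{\varrho(w)}(\cdot,\cdot,0)
\]
is nonzero for some $w\in\cV$. Set $[w]=\|\mathsf Xw\|_{L^2(\R^2)}$. Then $[w]\ls\|\varrho(w)\|_1$, as $\cV$ has finite dimension.

For a linear form $\ell$ on $\cV$, write $\ell\circ\sP_0=\Re(w^\ell,\cdot)$ and $\varrho^\ell=\Re\jb{w^\ell,i\phi}$. The function $\widehat{\varrho^\ell}$ is real analytic with bounded derivatives. By \eqref{eq:null} it vanishes to second order at $0$. Let $n=(n',n_3)=O^{-1}\be$. The Fourier slice formula gives, for $\rho\in\mathcal S$,
\[
\ell(\sP_0\cT_{O,b,\delta}[\rho])=\frac{(2\pi)^{-2}}{1-\delta n_3}\int_{\R^2}e^{ib\cdot O\eta}\,\widehat{\varrho^\ell}(O\eta)\,\big(n\cdot\widehat G(\eta)\be\big)\,\widehat\rho(-\eta/10)\,d\eta',
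\]
where $\eta=(\eta',\eta_3)$ and $\eta_3=\delta\,n'\cdot\eta'/(1-\delta n_3)$. The product $\widehat{\varrho^\ell}(O\eta)\widehat G(\eta)$ is bounded, with gradient $O(1/|\eta|)$. For both systems, $n\cdot\widehat G(\eta',0)\be=n_3|\eta'|^{-2}$. Take $\rho=\varrho(w)$ and expand in $\eta_3$. We obtain the first part of \eqref{eq:Texp}, with
\begin{equation}\label{eq:Tformula}
\ell(T_{O,b}w)=c_p\int_{\R^2}e^{ib\cdot O(\eta',0)}\,\widehat{\varrho^\ell}(O(\eta',0))\,\frac{(n'\cdot\eta')^p}{|\eta'|^2}\,(\mathsf Xw)(-\eta'/10)\,d\eta'
\end{equation}
and $c_p\ne0$. The second part holds because $T_{O,b}w$ depends only on $\mathsf Xw$.

\step{Nondegeneracy.} Suppose that $[w]\ne0$ and that $\ell(T_{O,b}w)=0$ for all $O\in\mathcal O$ and $b\in\R^3$. Then the integrand in \eqref{eq:Tformula} vanishes. Since $n'\ne0$, analyticity forces $\widehat{\varrho^\ell}=0$ on each plane $(O\be)^\perp$. These planes cover an open set, so $\varrho^\ell=0$.

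The forms $\ell$ such that $\varrho^{\ell\circ e^{\tau\cL}}=0$ for all $\tau\in[0,1]$, hence for all $\tau$, make up an invariant subspace. On it $\cL^*w^\ell=iH_0w^\ell$. All eigenvalues of $\cL^*$ there have real part $\gamma$, so this subspace is trivial.

Therefore, whenever $\ell\ne0$ and $[w]\ne0$, we have $\ell(e^{\tau\cL}T_{O,b}w)\ne0$ for some $O$, $b$ and $\tau\in[0,1]$. By compactness there is $b_0$ such that
\[
\max_{O,\ |b|\le b_0,\ \tau\in[0,1]}|\ell(e^{\tau\cL}T_{O,b}w)|\gtrsim\|\ell\|\,[w].
\]
Fix $\ell_0\ne0$ with $|\ell_0|\le[\,\cdot\,]$, and take $\ell=\ell_0\circ e^{L\cL}$. Then \eqref{eq:flow} gives \eqref{eq:Tlow}.
\end{proof}

\section{Superposition of fast packets}\label{sec:packets}

From now on subscripts label packets, not dyadic blocks. We set
\[
\la_k=\exp\big((1+\theta)^k\big),\qquad\mu_k=10^k,\qquad\delta_k=\frac{\la_k}{\la_{k+1}}=\la_k^{-\theta},\qquad\kappa_k=\frac{\delta_k\mu_{k+1}}{\la_{k+1}}
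\]
for $k\ge k_0-2$. The number $\theta>0$ is small depending on $\phi$, and $k_0$ is large depending on $\theta$. Implicit constants are independent of $k$, of $k_0$, and of the number of packets. We write $\la^{a+}$ for $\la^{a+C\theta}$, with $C$ independent of $\theta$. We write $\la_k^{o(1)}$ for a factor between $\mu_k^{-C}$ and $\mu_k^C$.

\subsection{The trajectories}

We first choose $w_k\in\cV$, $\widetilde O_k\in\mathcal O$, $|b_k|\le b_0$ and $L_k>0$ such that
\begin{equation}\label{eq:chain}
w_k=\kappa_k\delta_k^p\,e^{L_k\cL}T_{\widetilde O_k,b_k}w_{k+1},\qquad[w_k]=\la_k^{-1/5},\qquad\|w_k\|_2\le\la_k^{-1/5+o(1)},
\end{equation}
\begin{equation}\label{eq:gain}
\kappa_k\delta_k^pe^{\gamma L_k}\la_{k+1}^{-1/5}=\la_k^{-1/5+o(1)},\qquad\text{that is,}\quad e^{\gamma L_k}=\la_k^{1+(p+11/5)\theta+o(1)}.
\end{equation}
Given $w_{k+1}$, the maximum in \eqref{eq:Tlow} is continuous in $L$, and it is $\ls\jb L^Ce^{\gamma L}[w_{k+1}]$. So it equals $\la_k^{-1/5}/(\kappa_k\delta_k^p)$ for some $L\ls\log\la_k$. A maximizer gives the parameters at index $k$. Descending in this way we obtain arbitrarily long finite chains. For each $k$ the parameters lie in a compact set, so a diagonal argument gives an infinite chain.

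Define the times
\[
t_k=\sum_{j\ge k}\frac{L_j}{\mu_j^2},\qquad\tau_k=\mu_k^2t_k,\qquad\tau_k^*=\mu_k^2t_{k+1}=\tau_k-L_k .
\]
By \eqref{eq:gain}, $t_k\le1$, $\tau_k^*\ge1$, and $\gamma\tau_k=(\frac{100}{99}+O(\theta))\log\la_k$. Hence
\begin{equation}\label{eq:total}
e^{\gamma\tau_k}\le\la_k^{1.02}.
\end{equation}
Let $O_{k_0-2}=\mathrm{Id}$, $O_{k+1}=O_k\widetilde O_k$, $e_k=O_k\be$ and $\xi_k=\la_ke_k$. The trajectories are the straight lines given by
\[
\dot x_k=\xi_k,\qquad x_{k_0-2}(0)=0,\qquad x_{k+1}(t_{k+1})=x_k(t_{k+1})+O_kb_k/\mu_k .
\]
So packet $k+1$ meets packet $k$ at time $t_{k+1}$. On $[0,1]$ we have $|x_k|\le2\la_k$ by induction, and
\[
x_l(t)=(t-t_l)\xi_l+(t_l-t_{l-1})\xi_{l-1}+O(\la_{l-2}).
\]
The angle between $\xi_l$ and $\xi_{l-1}$ is $\pi/4$. Therefore, for $l\ge k_0$ and $t\in[0,1]$,
\begin{equation}\label{eq:geometry}
|x_l|\ge\la_l^{1-2\theta},\qquad|x_l-x_j|\ge\la_l^{1-2\theta}\quad\text{if }j\le l-2 .
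\end{equation}
For all $j<l$ the relative speed is at least $\la_l/2$, so
\begin{equation}\label{eq:passing}
\int_0^1\jb{x_l-x_j}^{-1}dt\ls\la_l^{-1+}.
\end{equation}

\subsection{A priori estimate}

Let $n\ge k_0$, and let $f_k^0\in\mathcal S$ satisfy $\|f_k^0\|_{\Sigma^{20}}\le\mu_k^{22}$ for $k_0\le k\le n$. Let $u$ be the global solution, with potentials $A,V$, whose datum is the sum of the packets
\[
u_k(0,x)=\la_k^{-1}e^{i\xi_k\cdot x}f_k^0(x-x_k(0)).
\]
After its instability has developed, a packet can no longer be compared with an explicit solution. We therefore define it by a \emph{linear} equation, driven by a truncation of the true potentials. Let
\[
\La_k=\la_k^{1/10},\qquad S_k=\chi(D/\La_k),\qquad\chi_k=\chi\big((x-x_k(t))/\la_k^{1/2}\big),
\]
and $\sA_k=\chi_kS_kA$, $\sV_k=\chi_kS_kV$. Define $u_k$, $f_k$ and $R$ by
\begin{gather*}
i\partial_tu_k=H(\sA_k,\sV_k)u_k,\qquad u=\sum_{k=k_0}^nu_k+R,\\
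u_k(t,x)=\la_k^{-1}e^{i\xi_k\cdot x-i\la_k^2t/2}f_k(t,x-x_k(t)).
\end{gather*}
All these functions are in $C([0,1],\mathcal S)$. Packets with index outside $[k_0,n]$ are zero. In the variable $y=x-x_k(t)$,
\begin{equation}\label{eq:fk}
i\partial_tf_k=H(\sA_k,\sV_k)f_k-(\xi_k\cdot\sA_k)f_k,\qquad J_0(u_k)=\la_k^{-1}e_k|f_k|^2+\la_k^{-2}J_0(f_k).
\end{equation}

\begin{proposition}\label{prop:packets}
On $[0,1]$ we have $\|f_k\|_{\Sigma^{20}}\le\mu_k^C$ for all $k$, and $\|R\|_{\Sigma^3}\le1/2$.
\end{proposition}

\begin{proof}
By continuity, it suffices to prove this on an interval $[0,T]$ on which $\|f_k\|_{\Sigma^{20}}\le\la_k^\theta$ for all $k$ and $\|R\|_{\Sigma^3}\le1$. There, Sobolev's embedding and \eqref{eq:geometry} give
\begin{equation}\label{eq:pointwise}
\begin{gathered}
|\nabla^if_k|\ls\la_k^\theta\jb y^{-12},\qquad|\nabla^iu_k|\ls\la_k^{i-1+}\jb{x-x_k}^{-12}\qquad(i\le6),\\
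|R|\ls\jb x^{-1},\qquad\|\jb{x-x_k}^{-3}\nabla^iR\|_2\ls\la_k^{i-3+}\qquad(i\le3).
\end{gathered}
\end{equation}

\step{Global bounds on the potentials.} Expand $|u|^2$, $J_0(u)$ and their derivatives. The diagonal terms $|u_l|^2$ and $J_0(u_l)$ are $O(\la_l^{-1+})$ in $L^1\cap H^{19}$. A product of two other factors, with $N\le3$ derivatives in total, is bounded in $L^1\cap L^2$ as follows:
\begin{itemize}
\item by $O(1)$, if both factors are $R$;
\item by $O(\la_l^{N-4+})$, for $u_l$ and $R$;
\item by $O(\la_l^{N-1+}\la_j^{-1}\jb{x_l-x_j}^{-2})\le O(\la_l^{N-2+}\jb{x_l-x_j}^{-1})$, for $u_j$ and $u_l$ with $j<l$.
\end{itemize}
In the last case we used \eqref{eq:geometry}, and the weight $\jb x^{-1/2}$ gains a further factor $\la_l^{-1/2+}$. Summing, and using \eqref{eq:passing},
\begin{gather*}
\|u\|_{L^2\cap L^\infty}+\||u|^2\|_{H^1}+\|J_0(u)\|_{L^1\cap L^2}\ls1,\\
\int_0^T\||u|^2\|_{H^2}+\|\nabla J_0(u)\|_2+\|\jb x^{-1/2}\nabla^2J_0(u)\|_2\,dt\ls1 .
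\end{gather*}
By \eqref{eq:coercive}, $\|A\|_6\ls1$, so $J$ is bounded in $L^1\cap L^2$. Convolution with $\nabla^2G$ is bounded on $L^2$ and on $L^2(\jb x^{-1}dx)$. We conclude that
\begin{equation}\label{eq:global}
\begin{gathered}
\|J\|_1+\|A\|_\infty+\|\nabla A\|_{H^1}+\|V\|_\infty+\|\nabla V\|_{H^2}\ls1,\\
\int_0^T\|\nabla^3A\|_2+\|\jb x^{-1/2}\nabla^4A\|_2\,dt\ls1 .
\end{gathered}
\end{equation}
For the second line we used that, by the first, multiplication by $A$ is bounded on $H^2$.

\step{The potentials near a packet.} Fix $k$, and drop this index from $\la,\La,S,f,\sA,\sV$. Note that $\La^{20}=\la^2$. Let $A_l=G*J_0(u_l)$, and define $A^{\rm e}$ by
\[
A=A_{k-1}+A_k+A_{k+1}+A^{\rm e}.
\]
For $|l-k|\le1$, \eqref{eq:fk} and \eqref{eq:riesz} give
\begin{equation}\label{eq:mean}
|\nabla^iSA_l|\ls\la^{-1+}\jb{x-x_l}^{-1}\quad(i\le20),\qquad\|(1-S)A_l\|_{H^1}\ls\La^{-20}\la^{-1+}.
\end{equation}
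For $i=21$ the first bound holds with an extra factor $\La$. In $L^2$ the second gains a factor $\La^{-1}$. We claim that on the ball $\mathcal B=\{|y|\le2\la^{1/2}\}$, for $1\le i\le21$,
\begin{equation}\label{eq:external}
\begin{gathered}
|SA^{\rm e}|+|SV|\ls\la^{-1+},\qquad|\nabla^iSV|\ls\La^{i-1/2}\la^{-2+},\\
|\nabla^iSA^{\rm e}|\ls\la^{-1-i+}+\La^{i-1/2}\la^{-3+},\\
\la\|(1-S)A^{\rm e}\|_{L^1_tL^2(\mathcal B)}+\|(1-S)V\|_{L^1_tL^2(\mathcal B)}\ls\La^{-2}\la^{-2+}.
\end{gathered}
\end{equation}

To see this, let $u^\sharp=u_{k-1}+u_k+u_{k+1}$ and $\mathcal B'=\{|y|\le\la^{1-3\theta}\}$. By \eqref{eq:geometry} and \eqref{eq:pointwise}, and since $\|R\|_{\Sigma^3}\le1$,
\[
\|\nabla^i(u-u^\sharp)\|_{L^2(2\mathcal B')}\ls\la^{i-3+}\quad(i\le1),\qquad\|u\|_{L^2\cap L^\infty(2\mathcal B')}\ls\la^{-1+}.
\]
Thus $\|J\|_{L^1\cap L^2(2\mathcal B')}\ls\la^{-1+}$. Since $\|J\|_1\ls1$, we get $|A|\ls\la^{-1+}$ on $\mathcal B'$. Consequently
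\[
\|J-J_0(u^\sharp)\|_{L^2(\mathcal B')}\ls\la^{-3+},\qquad\||u|^2\|_{L^2(\mathcal B')}\ls\la^{-2+},
\]
and both sources are bounded in $L^1(\R^3)$. Split them into their parts inside and outside $\mathcal B'$, and use the kernel bounds
\[
|\nabla^iSG(x)|\ls(\La^{-1}+|x|)^{-1-i},\qquad|(1-S)G(x)|\ls|x|^{-1}\jb{\La x}^{-10}.
\]
This proves \eqref{eq:external} for $V$ and for $G*(J-J_0(u^\sharp))$.

The rest of $A^{\rm e}$ comes from the cross terms in $J_0(u^\sharp)$. These have the form $e^{i\zeta\cdot x}q$, where $\zeta=\pm(\xi_l-\xi_j)$, $|\zeta|\ge\la/2$, and $\|q\|_{H^2}+\|q\|_{W^{5,1}}\ls\la^{-1+}\jb{x_l-x_j}^{-1}$. On the Fourier side,
\begin{gather*}
\|(1-S)G*(e^{i\zeta\cdot x}q)\|_2\ls\la^{-2}\|q\|_{H^2},\\
\|SG*(e^{i\zeta\cdot x}q)\|_{W^{21,\infty}}\ls\La^{22}\la^{-5}\|q\|_{W^{5,1}}\ls\la^{-3}.
\end{gather*}
By \eqref{eq:passing}, the first quantity has time integral $O(\la^{-4+})$. The claim follows.

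\step{The profiles.} Let $\Phi=(e_k\cdot Ge_k)*|f|^2$. Write \eqref{eq:fk} as
\[
i\partial_tf=(-\tfrac12\Delta-\Phi)f+\mathcal Pf,\qquad\mathcal P=\cD(\sA)+\tfrac12|\sA|^2+\sV-U,
\]
where
\[
U=(\chi_kS-1)\Phi+\la^{-1}\chi_kS\,e_k\cdot G*J_0(f)+\chi_k\,\xi_k\cdot S(A_{k-1}+A_{k+1}+A^{\rm e}).
\]
We have $|\nabla^i\Phi|\ls\la^{0+}\jb y^{-1}$ for $i\le20$, by \eqref{eq:riesz}. Also $\|(1-S)\Phi\|_{W^{20,\infty}}\ls\La^{-1/2}\la^{0+}$, since $\nabla^2\Phi\in H^{20}$. The packets $k\pm1$ spend a time $O(\la^{-1/2})$ in $2\mathcal B$. So \eqref{eq:mean} and \eqref{eq:external} give
\[
\sup_t\big(\|\sA\|_{W^{21,\infty}}+\|\sV\|_{W^{20,\infty}}\big)+\int_0^T\|\nabla U\|_{W^{19,\infty}}dt\ls\la^{-1/20+}.
\]
Hence $\int_0^T\|[\partial^\alpha,\mathcal P]f\|_2\,dt\ls\la^{-1/20+}$ for $|\alpha|\le20$.

The operator $\mathcal P$ is symmetric, so $\|f\|_2$ is conserved. It changes the Hartree energy $\|\nabla f\|_2^2-\int\Phi|f|^2$ only through $[\nabla,\mathcal P]$ and $[\Phi,\mathcal P]=-i\sA\cdot\nabla\Phi$, hence by at most $1$. Since $\int\Phi|f|^2\ls\|f\|_2^3\|\nabla f\|_2$, we get $\|f\|_{H^1}\le\mu_k^C$. For $|\alpha|=N\ge2$,
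\[
\|[\partial^\alpha,\Phi]f\|_2\ls\|f\|_{H^{N-1}}^3.
\]
Indeed $\|\nabla^i\Phi\|_\infty\ls\|f\|_{H^i}^2$ for $1\le i<N$ by Hardy's inequality, and $\|\nabla^N\Phi\|_3\ls\|f\|_{H^{N-1}}^2$. Induction on $N$ gives $\|f\|_{H^{20}}\le\mu_k^C$. Then \eqref{eq:moment} gives $\|f\|_{\Sigma^{20}}\le\mu_k^C$.

\step{The remainder.} We have $R(0)=0$ and $i\partial_tR=H(A,V)R+\sum_kF_k$, where
\[
F_k=\cD(a)u_k+qu_k,\qquad a=A-\sA,\qquad q=\tfrac12(|A|^2-|\sA|^2)+V-\sV .
\]
Let $\|\cdot\|_*=\|\jb y^{-9}\cdot\|_2$. Interpolation on unit cubes gives $\|\nabla^ia\|_*\ls\la^i\|a\|_*+\la^{i-N}\|\nabla^Na\|_*$ for $i\le N$, and likewise for $q$. Since $\jb x\ls\la\jb y$, \eqref{eq:pointwise} yields
\[
\|F_k\|_{\Sigma^3}\ls\la^{3+}\|a\|_*+\la^{2+}\|q\|_*+\la^{-1+}\big(\|\nabla^4a\|_*+\|\nabla^3q\|_*\big).
\]
The region $|y|\ge\la^{1/2}$ contributes $O(\la^{-15/4})$ to $\|a\|_*$ and $\|q\|_*$. In its complement $a=(1-S)A$ and $V-\sV=(1-S)V$. By \eqref{eq:mean} and \eqref{eq:external}, the first two terms therefore have time integral $O(\La^{-1}\la^{0+})$. By \eqref{eq:global}, the last has time integral $O(\la^{-1/2+})$. Thus $\int_0^T\|F_k\|_{\Sigma^3}dt\ls\la_k^{-1/10+}$.

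Finally, commute up to three derivatives with $H(A,V)$. The main terms are $\nabla^iA\,\nabla^{4-i}R$ with $1\le i\le4$. For $i=4$ we use $\|\jb xR\|_\infty\ls\|R\|_{\Sigma^3}$, and for all other terms Sobolev's embedding. Together with \eqref{eq:moment},
\[
\frac d{dt}\|R\|_{\Sigma^3}\ls\big(1+\|\nabla^3A\|_2+\|\jb x^{-1/2}\nabla^4A\|_2\big)\|R\|_{\Sigma^3}+\sum_k\|F_k\|_{\Sigma^3}.
\]
By \eqref{eq:global}, $\|R\|_{\Sigma^3}\ls\sum_{k\ge k_0}\la_k^{-1/20}$. Hence $\|R\|_{\Sigma^3}\le1/2$ for large $k_0$.
\end{proof}

\subsection{The effective equation}

All estimates in the last proof now hold on $[0,1]$.

\begin{lemma}\label{lem:effective}
There is a real phase $\vartheta_k$, with $\vartheta_k(0)=0$, such that the function $v=v_k$ defined by
\[
f_k(t,y)=\mu_k^2e^{i\vartheta_k(t)}v_k(\tau,Y),\qquad\tau=\mu_k^2t,\quad Y=\mu_kO_k^{-1}y,
\]
satisfies, up to an error $O(\la_k^{-7/4})$ in $L^1([0,\mu_k^2],L^2)$,
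\begin{gather*}
\partial_\tau v=-i\big(-\tfrac12\Delta+\omega-K*|v|^2\big)v+\mathcal F(v),\\
\mathcal F(v)=\cR_k(v)+i(W^++W^-)v+(i\alpha_1\cdot Y+\alpha_2\cdot\nabla)v .
\end{gather*}
Here $\cR_k$ is a cubic map independent of $\tau$, of $n$ and of the data, $\alpha_1(\tau),\alpha_2(\tau)\in\R^3$, and
\[
W^\pm=\frac{\la_k}{\mu_k^2\la_l}\,e_k\cdot\big(G*e_l|f_l|^2\big)(y+x_k-x_l),\qquad l=k\pm1 .
\]
Moreover $\|\cR_k(\phi)\|_2\ls\la_k^{-1+}$, and there is $\pi(\tau)\ge0$ with $\int\pi\,d\tau\ls\la_k^{-1+}$ such that
\begin{equation}\label{eq:Fbounds}
\|\mathcal F(\phi)\|_2\le\pi,\qquad\|\mathcal F(v)-\mathcal F(\phi)\|_2\le\pi\|v-\phi\|_{\Sigma^1}.
\end{equation}
\end{lemma}

\begin{proof}
Insert $\sA=\chi_kS(A_{k-1}+A_k+A_{k+1}+A^{\rm e})$ in \eqref{eq:fk}. We measure errors in $L^1_tL^2$. The term $|\sA|^2f$ is $O(\la^{-2+})$. By \eqref{eq:pointwise} and \eqref{eq:mean}, replacing $\chi_kSA_l$ by $A_l$ also costs $O(\la^{-2+})$. The field of the packet itself gives
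\[
(\cD(A_k)-\xi_k\cdot A_k)f=-\Phi f+\la^{-1}\big[\cD(G*e_k|f|^2)f-(e_k\cdot G*J_0(f))f\big]+O(\la^{-2+}).
\]
The middle term, rescaled and multiplied by $-i$, defines $\cR_k$. For $l=k\pm1$ we get $-\mu_k^2W^\pm f$, plus terms of size $\la^{-1+}\jb{x_l-x_k}^{-1}$. The latter are $O(\la^{-2+})$ by \eqref{eq:passing}.

By \eqref{eq:external} and Taylor's formula at $y=0$, the terms containing $A^{\rm e}$ and $\sV$ equal
\[
(a_0+a_1\cdot y+ia_2\cdot\nabla)f+O(\La^{3/2}\la^{-2+}),
\]
with real $a_j(t)$ and $|a_1|+|a_2|\ls\la^{-1+}$. We take $\vartheta_k=\omega\mu_k^2t-\int_0^ta_0$. Rescaling costs only powers of $\mu_k$. Finally, \eqref{eq:Fbounds} follows from Hardy's inequality for $\cR_k$, and from \eqref{eq:passing} and $|W^\pm|\ls\la^{0+}\jb Y\jb{x_{k\pm1}-x_k}^{-1}$.
\end{proof}

\section{Nonuniqueness}\label{sec:nonunique}

Write $\cT_k=\cT_{\widetilde O_k,b_k,\delta_k}$ and $z_k=v_k-\phi$. For $n>k_0$ and $\epsilon\in\{0,1\}$, let $u^{n,\epsilon}$ be the solution of Section \ref{sec:packets} with
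\begin{equation}\label{eq:choice}
\begin{aligned}
z_k(0)&=-\cL^{-1}\sP\cR_k(\phi)-\kappa_ke^{-\tau_k^*\cL}\cT_k[|\phi|^2]\qquad(k_0\le k<n),\\
z_n(0)&=-\cL^{-1}\sP\cR_n(\phi)+\epsilon\,e^{-\tau_n\cL}w_n .
\end{aligned}
\end{equation}
Here $\cL^{-1}$ is the inverse on the range of $\sP$. These are small elements of that range, so $\|f_k^0\|_{\Sigma^{20}}\le\mu_k^{22}$. The terms without $\epsilon$ cancel in advance the perturbations which are common to both solutions. Only the datum of the fastest packet depends on $\epsilon$.

\subsection{The cascade}

\begin{proposition}\label{prop:cascade}
For $k_0\le k\le n$ we have $z_k(\tau_k)=\epsilon w_k+r_k+r_k'$, where
\[
r_k\in\cV,\qquad\|r_k\|_2\le\la_k^{-1/5-\theta/2},\qquad\|r_k'\|_2\le\la_k^{-1/5-g/2}.
\]
\end{proposition}

\begin{proof}
We argue by descending induction. Write $\la=\la_k$, $z=z_k$ and $\Gamma(\tau)=e^{\gamma(\tau-\tau_k)}$, for $0\le\tau\le\tau_k$. By \eqref{eq:flow} and \eqref{eq:total},
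\begin{equation}\label{eq:Gamma}
\la^{-1.02}\le\Gamma\le1,\qquad\|e^{(\tau-\tau')\cL}\|\ls\la^{o(1)}\Gamma(\tau)/\Gamma(\tau')\quad(\tau'\le\tau).
\end{equation}
For $k<n$, let $\rho=|v_{k+1}(\tau_{k+1})|^2$ be the density of packet $k+1$ at the collision. By the induction hypothesis,
\begin{equation}\label{eq:rho}
\big\|\rho-|\phi|^2-\varrho(\epsilon w_{k+1}+r_{k+1})\big\|_1\ls\la_{k+1}^{-1/5-g/2}.
\end{equation}
The main term of $z$ will be
\[
Z(\tau)=\kappa_ke^{(\tau-\tau_k^*)\cL}\cT_k[\rho-|\phi|^2]\quad(k<n),\qquad Z(\tau)=\epsilon\,e^{(\tau-\tau_n)\cL}w_n\quad(k=n).
\]
By \eqref{eq:flow}, \eqref{eq:chain} and \eqref{eq:gain}, $\|Z\|_2\ls\la^{-1+}+\la^{-1/5+}\Gamma$.

\step{The linear response.} We claim that
\begin{equation}\label{eq:linear}
e^{\tau\cL}z(0)+\int_0^\tau e^{(\tau-\tau')\cL}\mathcal F(\phi)\,d\tau'=Z(\tau)+O(\la^{-0.97})\quad\text{in }L^2.
\end{equation}
The contribution of $(1-\sP)\mathcal F(\phi)$ is $O(\la^{0.0102-1+})$, by \eqref{eq:flow} and \eqref{eq:Fbounds}. The terms with $\alpha_1$ and $\alpha_2$ are annihilated by $\sP$, by \eqref{eq:null}. The contributions of $\sP\cR_k(\phi)$ and of the first term in \eqref{eq:choice} add up to $-\cL^{-1}\sP\cR_k(\phi)=O(\la^{-1+})$. By \eqref{eq:Psi} and \eqref{eq:pointwise},
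\[
\|\sP(iW^+\phi)\|_2\ls\la^{0+}\jb{\la(\tau'-\tau_k^*)}^{-3},\qquad\|\sP(iW^-\phi)\|_2\ls\la^{0+}\jb{\la(\tau'-\tau_k)}^{-3}.
\]
For $W^-$, the times $\tau'\le\tau_k-1$ contribute $O(\la^{1.02-3+})$. Later times are amplified only by a constant, and contribute $O(\la^{-1+})$.

It remains to treat $W^+$, for $k<n$. Since $\|e^{-\tau\cL}\sP\|\ls1$, we may extend its integral to $[0,\tau_k]$, at a cost $O(\la^{-1+})$. Set $O=\widetilde O_k$ and $r=\la_{k+1}(\tau'-\tau_k^*)/\mu_k$. By the homogeneity and rotation covariance of $G$,
\[
\sP(iW^+\phi)=10\,\delta_k\int\Psi_{O\be}\Big(b_k+r(O\be-\delta_k\be)+\frac{OY'}{10}\Big)|v_{k+1}(100\tau',Y')|^2dY' .
\]
The continuity equation for $f_{k+1}$ gives $\|\jb{Y'}^3\partial_\tau|v_{k+1}|^2\|_1\ls\la^{0+}$. On $|\tau'-\tau_k^*|\le1$ we may therefore freeze the density and the propagator at $\tau'=\tau_k^*$, with an error
\[
\ls\la^{0+}\int|\tau'-\tau_k^*|\jb{\la(\tau'-\tau_k^*)}^{-3}d\tau'\ls\la^{-2+}.
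\]
The other times contribute less, since $e^{\gamma\tau_k^*}\le\la^{0.02}$. As $10\delta_k\,d\tau'=\kappa_k\,dr$ and $100\tau_k^*=\tau_{k+1}$, comparison with \eqref{eq:T} gives
\[
\int_0^{\tau_k}e^{(\tau_k^*-\tau')\cL}\sP(iW^+\phi)\,d\tau'=\kappa_k\cT_k[\rho]+O(\la^{-2+}).
\]
Apply $e^{(\tau-\tau_k^*)\cL}$ and add the contribution of the second term in \eqref{eq:choice}. This proves \eqref{eq:linear}.

\step{The nonlinear terms.} By Lemma \ref{lem:effective}, up to an error $O(\la^{-7/4})$ in $L^1L^2$,
\[
\partial_\tau z=\cL z+\mathcal F(\phi)+\mathcal N,\qquad\mathcal N=i(K*\varrho(z))z+i(K*|z|^2)v+\mathcal F(v)-\mathcal F(\phi).
\]
Interpolation with Proposition \ref{prop:packets} gives $\|z\|_{\Sigma^1}\ls\la^{0+}\|z\|_2^{0.95}$. Hence, by Hardy's inequality and \eqref{eq:Fbounds},
\[
\|\mathcal N\|_2\ls\la^{0+}\big(\|z\|_2^{1.95}+\pi\|z\|_2^{0.95}\big).
\]
Assume that $\|z\|_2\le\la^{-0.96}+\la^{-0.19}\Gamma$ up to time $\tau$; this holds strictly at time $0$. Then
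\[
\|z\|_2^{1.95}/\Gamma\ls\la^{-0.37},\qquad\|z\|_2^{0.95}/\Gamma\ls\la^{0.11}.
\]
Duhamel's formula, \eqref{eq:Gamma} and \eqref{eq:linear} give
\[
\|z(\tau)-Z(\tau)\|_2\ls\la^{-0.97}+\big(\la^{-0.37+}+\la^{-0.89+}+\la^{-0.73+}\big)\Gamma(\tau).
\]
This improves the assumption, which therefore holds on $[0,\tau_k]$. In particular
\[
z(\tau_k)=Z(\tau_k)+O(\la^{-0.36}).
\]
For $k=n$ this is the assertion, with $r_n=0$.

\step{The induction step.} For $k<n$, set
\[
r_k=\sP_0Z(\tau_k)-\epsilon w_k,\qquad r_k'=z(\tau_k)-\sP_0Z(\tau_k).
\]
By \eqref{eq:chain}, $r_k$ is the sum of three terms. They come from $r_{k+1}$, from the error in \eqref{eq:Texp}, and from the error in \eqref{eq:rho}. By \eqref{eq:gain},
\[
\|r_k\|_2\le\la^{-1/5+o(1)}\big(\la_{k+1}^{-\theta/2}+\delta_k+\delta_k^{-p}\la_{k+1}^{-g/2}\big).
\]
For small $\theta$ the bracket is $O(\la^{-\theta/2-\theta^2/2})$, which gives the bound on $r_k$. Finally, by \eqref{eq:flow} and $e^{\gamma L_k}\ge\la$,
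\[
\|r_k'\|_2\ls\la^{-1/5+}e^{-g\gamma L_k}+\la^{-0.36}\ls\la^{-1/5-g+}.
\]
This gives the bound on $r_k'$.
\end{proof}

\subsection{Proof of Theorem \ref{th:nonunique}}

\noindent\underline{Separation of the solutions.} Let $k_0\le k\le n$. By Proposition \ref{prop:cascade} and $\|\varrho(w_k)\|_1\gtrsim[w_k]=\la_k^{-1/5}$, the densities $|v_k(\tau_k)|^2$ for $\epsilon=0$ and $\epsilon=1$ differ by $\gtrsim\la_k^{-1/5}$ in $L^1$. Hence the two packets $u_k(t_k)$ differ by $\gtrsim\la_k^{-6/5}$ in $L^2$. By Proposition \ref{prop:packets}, the Fourier projection of $u^{n,\epsilon}$ to the ball $B(\xi_k,\la_k/2)$ equals $u_k+O(\la_k^{-3})$ in $L^2$. Therefore
\begin{equation}\label{eq:separation}
\|u^{n,1}(t_k)-u^{n,0}(t_k)\|_2\gtrsim\la_k^{-6/5},
\end{equation}
uniformly in $n$.

\step{Compactness.} For $0\le r<1$, Proposition \ref{prop:packets} gives $\|u_k\|_{H^r}\ls\la_k^{r-1}\mu_k^C$, which is summable. The datum of packet $k$ is independent of $n>k$ and of $\epsilon$. So $u^{n,0}(0)$ and $u^{n,1}(0)$ converge in every $H^r$, $r<1$, to the same limit $u_0$. The norm $\|u_0\|_{H^s}$ tends to $0$ as $k_0\to\infty$.

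For each $k_1$, the function $\sum_{k\le k_1}u_k+R$ is bounded in $\Sigma^3$, uniformly in $n$ and $t$. The remaining packets are uniformly small in $H^r$ when $k_1$ is large. Thus all $u^{n,\epsilon}(t)$ lie in a compact subset of $H^r$. By \eqref{eq:global}, $\partial_tu^{n,\epsilon}$ is bounded in $H^{-2}$. By the Arzel\`a-Ascoli theorem, along a subsequence,
\[
u^{n,\epsilon}\to u^{(\epsilon)}\quad\text{in }C([0,1],H^r),\qquad r<1,\quad\epsilon=0,1.
\]

\step{Passing to the limit.} Taking $r>1/2$, we see that $J_0(u^{n,\epsilon}(t))\to J_0(u^{(\epsilon)}(t))$ in $\mathcal D'$. These currents are bounded in $L^1\cap L^2$, so they converge weakly in $L^{6/5}$. The potentials satisfy \eqref{eq:global}. At fixed $t$, any weak limit of them solves \eqref{eq:poisson} for $u^{(\epsilon)}(t)$, and by coercivity this problem has only one solution in $\dot H^1$. Hence the potentials converge in $H^1_{\rm loc}$ for each $t$, with uniform bounds.

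Writing $A\cdot\nabla u=\nabla\cdot(Au)-(\nabla\cdot A)u$, we can now pass to the limit in \eqref{eq:pauli} and in the continuity equation. So $u^{(0)}$ and $u^{(1)}$ are solutions with datum $u_0$. By \eqref{eq:separation}, they differ at every time $t_k$, $k\ge k_0$. \qed

\end{document}
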